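\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\res}{\operatorname{res}}

\begin{document}
\title[Spaces of $\R$-places]{Embedding theorems for spaces of
$\R$-places of function fields, and the realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a formally real function field $K$ over a real closed field $R$, and
a real closed extension $F$ of $R$. We determine when the space $M(K)$ of
$\R$-places embeds continuously in $M(KF)$, compatibly with restriction.
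This was known for $K=R(y)$. The criterion for that case holds for all
curves, while in every higher dimension an embedding exists if and only
if $F$ admits an $R$-rational place. The embedding is always unique. We
then show that a compact metrizable space is a space of $\R$-places if
and only if the second integral cohomology group of each of its closed
pairs is annihilated by $2$. In particular, the torus is not a space of
$\R$-places. An example shows that metrizability cannot be dropped.
\end{abstract}
\maketitle

%
%
\section{Introduction}
An {\bf $\R$-place} of a field $K$ is a place $\xi:K\rightarrow
\R\cup\{\infty\}=\PP^1(\R)$. We write $v_\xi$ for its valuation,
$\cO_\xi$ for its valuation ring, and $M(K)$ for the set of all
$\R$-places of $K$. Every ordering of $K$ induces an $\R$-place, and all
$\R$-places arise in this way. The resulting quotient topology on $M(K)$
is compact and Hausdorff, and it is the coarsest topology for which all
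evaluations $\xi\mapsto\xi(a)\in\PP^1(\R)$, $a\in K$, are continuous (see
\cite[\S9]{lam} and \cite[\S1]{b5}). A real closed field has only one
$\R$-place, whose valuation we denote by $v$.

For an extension $L|K$, the restriction $\res:M(L)\rightarrow M(K)$ is
continuous. As in \cite{kk}, we call an embedding $\iota$ of $M(K)$ in
$M(L)$ {\bf compatible with restriction} if it is a right inverse of
$\res$. Our starting point is the following result of K.~and
F.-V.~Kuhlmann \cite[Theorem~2 and Section~5]{kk}:

\begin{theorem}                                   \label{KK}
For an extension $F|R$ of real closed fields, $M(R(y))$ admits a
continuous embedding in $M(F(y))$ compatible with restriction precisely
when $vR$ is convex in $vF$. This embedding is unique.
\end{theorem}

For formally real $F$, they obtain embeddings by passing to a real
closure of $F$, and they show that the result depends only on the induced
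$\R$-place of $F$. Their proofs use a description of $M(R(y))$ by cuts
and balls in $R$. Koprowski and K.~Kuhlmann \cite{kok} extended this
description to curves. We will work with rational points instead, which
allows us to treat all dimensions.

Take a formally real function field $K|R$. As $K|R$ is regular,
$K\otimes_R F$ is a domain; its quotient field will be denoted by $KF$.
We say that an embedding of $M(K)$ in $M(KF)$ {\bf lies over} $\xi\in
M(F)$ if all places in its image extend $\xi$. In Sections~\ref{sectemb}
and~\ref{sectobs}, we will prove:

\begin{theorem}                                   \label{main}
Take a real closed field $R$, a formally real function field $K|R$ of
transcendence degree $n\geq 1$, a formally real extension $F|R$, and
$\xi\in M(F)$. There is at most one continuous embedding of $M(K)$ in
$M(KF)$ which is compatible with restriction and lies over $\xi$.
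\sn
a) \ If $n=1$, it exists if and only if $vR$ is convex in $v_\xi F$.
\sn
b) \ If $n\geq 2$, it exists if and only if $\xi$ is the composition of
an $R$-rational place of $F$ with the $\R$-place of $R$.
\end{theorem}

Here, a place is {\bf $R$-rational} if it is the identity on $R$ and has
residue field $R$. For real closed $F$, every embedding lies over the
unique $\xi$, so Theorem~\ref{main} extends Theorem~\ref{KK} to all
function fields. For other $F$, it covers the embeddings obtained from
real closures, but we make no claim about embeddings along which the
restriction to $F$ varies. (The wording of \cite[Theorem~2]{kk} includes
these, but necessity is proved there for real closed $F$.)

The conditions in a) and b) differ even for archimedean fields. If $R$ is
the field of real algebraic numbers, then $M(\R(y))\rightarrow M(R(y))$
is a homeomorphism by \cite{kmo}, whereas $M(\R(x,y))\rightarrow
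M(R(x,y))$ has no continuous right inverse.

\smallskip
Our second topic is the question which compact Hausdorff spaces are {\bf
realizable}, that is, homeomorphic to some $M(K)$. Efrat and Osiak
\cite{eo} showed that realizability passes to closed subspaces, finite
disjoint unions, and products with boolean spaces. The cases of the torus
and of general products are posed as open problems in \cite{kk}, where it
is shown that certain natural embeddings of products are never
continuous. Banakh, Kholyavka, K.~Kuhlmann, Machura and Potyatynyk
\cite{b5}, building on \cite{bp}, proved that for a totally archimedean
field $k$, the space $M(k(x,y))$ has dimension $2$, but cohomological
dimension $1$ for $2$-divisible coefficients. We show that the prime $2$
plays this role for every field, and that for metrizable spaces it
accounts for the only obstruction. Write $\check H^2$ for the second
\v{C}ech cohomology group with coefficients in $\Z$, and consider the
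following condition on a compact Hausdorff space $X$:
\begin{equation}
2\cdot\check H^2(Y,Z)\>=\>0\quad\mbox{for all closed sets }
Z\subseteq Y\subseteq X\>.                         \tag{C}
\end{equation}

\begin{theorem}                                   \label{real}
a) \ For every formally real field $K$, the space $M(K)$ satisfies
{\rm (C)}.
\sn
b) \ Every non-empty compact metrizable space which satisfies {\rm (C)}
embeds in $M(\Q(x_1,x_2,\ldots))$ and is realized by a countable field.
\sn
Hence a compact metrizable space is realizable if and only if it
satisfies {\rm (C)}.
\end{theorem}

Condition (C) holds if $X$ has covering dimension at most $1$. So all
finite graphs, the solenoids and the Menger curve are realizable. On the
other hand, part a) answers both questions from \cite{kk}:

\begin{corollary}                                 \label{prod}
If $X_1$ and $X_2$ are compact Hausdorff spaces, neither of them boolean,
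then $X_1\times X_2$ has no continuous injection into any space of
$\R$-places. In particular, the torus is not realizable, nor is any space
containing a disc. A product of two realizable spaces is realizable if
and only if one of them is boolean.
\end{corollary}

We prove part a) and the corollary in Section~\ref{sectcoh}. For part b),
we show in Section~\ref{sectline} that (C) provides many line subbundles
in every real vector bundle. In Section~\ref{sectreal} we use them to
lift mappings through blow-ups. In the final Section~\ref{sectex} we
construct a non-metrizable space which satisfies (C) but is not
realizable.

%
%
\section{$\R$-places and simple roots}
The {\bf real holomorphy ring} $H(K)$ of a formally real field $K$ is the
intersection of the rings $\cO_\xi\,$, $\xi\in M(K)$. It contains $\Q$,
and the sets $\{\xi\mid\xi(b)>0\}$, $b\in H(K)$, form a subbasis of
$M(K)$ (see \cite[\S9]{lam}). Thus the theorems of Stone--Weierstrass and
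Tietze yield the following well known fact:

\begin{lemma}                                     \label{SW}
Every continuous real function on a closed subset of $M(K)$ is a uniform
limit of functions $\xi\mapsto\xi(b)$ with $b\in H(K)$.
\end{lemma}

Take a non-zero vector $u\in K^m$ and $\xi\in M(K)$. If we divide $u$ by
a coordinate $u_j$ of least value and then apply $\xi$, we obtain a
non-zero vector in $\R^m$. The line it spans does not depend on the
choice of $j$ and will be denoted by $\xi[u]$. The mapping $\xi\mapsto
\xi[u]\in\PP^{m-1}(\R)$ is continuous, since it is continuous on each of
the open sets $\{\xi\mid\xi(u_i/u_j)\ne\infty\mbox{ for all }i\}$.

The next two lemmas are versions of standard facts; see \cite{ep} for the
valuation theory used in their proofs.

\begin{lemma}                                     \label{root}
Take a finite extension $E'=E(t)$ of a formally real field $E$, and let
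$q$ be the minimal polynomial of $t$.
\sn
a) \ If $\xi\in M(E)$, $q\in\cO_\xi[T]$, and $\mu\in\R$ is a simple root
of $\xi(q)$, then $\xi$ has exactly one extension $\xi'\in M(E')$ with
$\xi'(t)=\mu$.
\sn
b) \ If these assumptions hold for all $\xi$ in a closed set $Y\subseteq
M(E)$, with $\mu=\mu(\xi)$ continuous, then $\xi\mapsto\xi'$ is
continuous on $Y$.
\end{lemma}
\begin{proof}
Let $B$ be the integral closure of $\cO_\xi$ in $E'$. As $\cO_\xi$ is
integrally closed, $q'(t)B\subseteq\cO_\xi[t]$. The homomorphism
$\cO_\xi[t]\rightarrow\R$ which extends $\xi$ and sends $t$ to $\mu$ does
not vanish on $q'(t)$. So it has a unique extension $\varphi:B\rightarrow
\R$. The extensions of $\cO_\xi$ to $E'$ are the localizations of $B$ at
the primes above the maximal ideal of $\cO_\xi\,$. Hence $\varphi$
extends to exactly one $\R$-place of $E'$, with valuation ring
$B_{\ker\varphi}\,$. This proves a).

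The set of all $\xi'\in M(E')$ with $\xi'|_E\in Y$ and $\xi'(t)=
\mu(\xi'|_E)$ is compact. By a), restriction maps it bijectively, hence
homeomorphically, onto $Y$.
\end{proof}

\begin{lemma}                                     \label{unram}
Take a finite extension $E'|E$ and $\zeta\in M(E')$ such that $v_\zeta
E'=v_\zeta E$. Then $E'=E(t)$ for some $t\in\cO_\zeta$ whose minimal
polynomial $q$ lies in $\cO_\zeta[T]$ and for which $\zeta(t)$ is a
simple root of $\zeta(q)$.
\end{lemma}
\begin{proof}
Let $\cO_1=\cO_\zeta,\cO_2,\ldots,\cO_m$ be the extensions of
$\cO_\zeta\cap E$ to $E'$. By the Chinese Remainder Theorem, there is
$t\in\cO_1$ which lies in the maximal ideals of $\cO_2,\ldots,\cO_m$ and
for which $\zeta(t)$ is a non-zero generator of the residue field
extension. Over the henselization of $E$, the characteristic polynomial
$\chi$ of $t$ is the product of its characteristic polynomials in the $m$
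henselizations of $E'$. All factors but the first reduce to powers of
$T$. There is no defect in residue characteristic $0$, so the degree of
the first factor is the residue degree, and it reduces to the minimal
polynomial of $\zeta(t)$. Thus $\zeta(t)$ is a simple root of
$\zeta(\chi)$. Since $\chi$ is a power of $q$, we obtain $\chi=q$.
\end{proof}

%
%
\section{Embeddings of $M(K)$ in $M(KF)$}          \label{sectemb}
In this section and the next, $R$, $K$, $n$, $F$ and $\xi$ are as in
Theorem~\ref{main}. A continuous embedding of $M(K)$ in $M(KF)$ which is
compatible with restriction and lies over $\xi$ will be called a {\bf
$\xi$-embedding}. The set
\[
\cO\>:=\>\{ru\mid r\in R\,,\;u\in\cO_\xi\}
\]
is the smallest valuation ring of $F$ containing $R$ and $\cO_\xi\,$. Its
residue field $\ovl F$ contains $R$, and the condition in part b) of
Theorem~\ref{main} says that $\ovl F=R$.

We fix a smooth finitely generated $R$-algebra $A$ with quotient field
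$K$. Its set $V$ of $R$-points is non-empty by the Artin--Lang Theorem.
For this and the other facts from semialgebraic geometry that we use, see
\cite{bcr}. An $\R$-place of $K$ or $KF$ is {\bf centered at} $p\in V$ if
it vanishes on all $a\in A$ with $a(p)=0$. Every $p\in V$ is a regular
$F$-point of $A\otimes_R F$, so its local ring is dominated by the ring
of an $F$-rational place of $KF$. Composing this place with $\xi$, we see
that $\xi$ has an extension in $M(KF)$ centered at $p$.

\begin{lemma}                                     \label{eval}
For every non-zero $h\in KF$ there is a non-zero $g\in A$ with the
following property. If $p\in V$ and $g(p)\ne 0$, then $h(p)\in F$ is
defined and non-zero, and
\[
\theta(h)\>=\>\xi(h(p))
\]
for every $\theta\in M(KF)$ which extends $\xi$ and is centered at $p$.
\end{lemma}
\begin{proof}
It suffices to find, for non-zero $a\in A\otimes_R F$, some $g\ne0$ such
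that $a(p)\ne 0$ and $\theta(a/a(p))=1$ for all such $p$ and $\theta$.
Write $a=\sum a_jf_j$ with $f_j\in F$ and with $a_j\in A$ linearly
independent over $R$. After dividing by an element of $F$, we can assume
that all $f_j$ lie in $\cO$ and one of them is $1$. Choose an $R$-linear
mapping $\lambda:\ovl F\rightarrow R$ with $\lambda(1)=1$, and set
$g:=\sum\lambda(\ovl{f_j})a_j\ne 0$.

Suppose that $g(p)\ne 0$. Since $g(p)=\lambda(\ovl{a(p)})$, the element
$a(p)$ is a unit of $\cO$. So we can write $f_j/a(p)=r_ju_j$ with $r_j\in
R$ and $u_j\in\cO_\xi\,$. Then
\[
\frac{a}{a(p)}-1\>=\>\sum_j u_j\cdot r_j\,(a_j-a_j(p))\>,
\]
and $\theta$ sends each summand to $0$.
\end{proof}

For non-zero $g\in A$, let $\Gamma_g$ be the set of all $\theta\in M(KF)$
which extend $\xi$ and are centered at some $p\in V$ with $g(p)\ne 0$. We
define the compact set
\[
\Gamma(K)\>:=\>\bigcap_{0\ne g\in A}\ovl{\Gamma_g}\>\subseteq\>M(KF)\>.
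\]
All of its elements extend $\xi$. The following lemma is a variant of the
density of composite places proved in \cite{bkk}.

\begin{lemma}                                     \label{onto}
Restriction maps $\Gamma(K)$ onto $M(K)$.
\end{lemma}
\begin{proof}
Since $\Gamma_{gg'}\subseteq\Gamma_g\cap\Gamma_{g'}$, by compactness it
suffices to show that each $\res(\Gamma_g)$ is dense. Take $\zeta\in
M(K)$, elements $b_1,\ldots,b_m\in H(K)$ and $c\in\Q$ with
$\zeta(b_j)>c>0$ for all $j$. Replacing $g$ by a multiple, we can assume
that it satisfies Lemma~\ref{eval} for all $b_j\,$. In an ordering which
induces $\zeta$, we have $b_j>c$. By the Artin--Lang Theorem, there is
$p\in V$ with $g(p)\ne 0$ and $b_j(p)>c$ for all $j$. If $\theta\in
\Gamma_g$ is centered at $p$, then $\theta(b_j)\geq c>0$ for all $j$.
\end{proof}

\begin{proposition}                               \label{crit}
A $\xi$-embedding exists if and only if $\res$ is injective on
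$\Gamma(K)$. In this case, it is the inverse of $\res:\Gamma(K)
\rightarrow M(K)$ and hence unique.
\end{proposition}
\begin{proof}
If $\res$ is injective on $\Gamma(K)$, then by Lemma~\ref{onto} and
compactness, its inverse is a $\xi$-embedding. Conversely, take a
$\xi$-embedding $\iota$, a non-zero $h\in KF$, and $g$ as in
Lemma~\ref{eval}. If $\theta\in\Gamma_g$ is centered at $p$, then so is
$\iota(\res\theta)$. Therefore,
\[
\theta(h)\>=\>\iota(\res\theta)(h)
\]
holds on $\Gamma_g\,$, and by continuity on $\Gamma(K)$. As $h$ was
arbitrary, $\iota\circ\res$ is the identity on $\Gamma(K)$. In view of
Lemma~\ref{onto}, this proves our assertions.
\end{proof}

We will now show that the conditions of Theorem~\ref{main} are
sufficient. The first case uses the construction of \cite[Section~9]{kk}.

\begin{proposition}                               \label{suff}
A $\xi$-embedding exists if $\ovl F=R$, and also if $n=1$ and $vR$ is
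convex in $v_\xi F$.
\end{proposition}
\begin{proof}
Assume that $\ovl F=R$, and let $\mathcal M$ be the maximal ideal of
$\cO$. Every non-zero element of $A\otimes_R F$ has a multiple by an
element of $F$ which lies in $A\otimes_R\cO$ but not in the prime ideal
$A\otimes_R\mathcal M$. So the localization at this ideal is a valuation
ring of $KF$ with residue field $K$. If $\Pi$ is its $K$-rational place,
then $\zeta\mapsto\zeta\circ\Pi$ is a $\xi$-embedding.

\smallskip
Now assume that $n=1$ and $vR$ is convex in $v_\xi F$. As $vR$ is
divisible, it is also convex in the divisible hull of $v_\xi F$. So we can
replace $F$ by its real closure for an ordering which induces $\xi$, and
compose with restriction afterwards. Take $\theta_1,\theta_2\in\Gamma(K)$
with the same restriction $\zeta$ to $K$. By Proposition~\ref{crit}, we
have to show that $\theta_1=\theta_2\,$.

First, we choose $y\in K\setminus R$ such that $v_\zeta K=v_\zeta R(y)$.
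If $v_\zeta K=vR$, then any $y$ will do. Otherwise, take $y_0\ne0$ with
$v_\zeta y_0\notin vR$. Then $v_\zeta R(y_0)=vR\oplus\Z v_\zeta y_0$ has
finite index in $v_\zeta K$. Hence the torsion free group $v_\zeta K/vR$
is cyclic, and we take $y$ such that its value generates this group.

Define $\Gamma(R(y))$ by means of the algebra $R[y]$. If $\theta$ is
centered at $p$ and $y$ is defined at $p$, then $\theta|_{F(y)}$ is
centered at $y(p)$. Moreover, a given non-zero element of $R[y]$ is
defined and non-zero outside of the zero set of some non-zero $g\in A$.
It follows that restriction to $F(y)$ maps $\Gamma(K)$ into
$\Gamma(R(y))$. By Theorem~\ref{KK} and Proposition~\ref{crit}, the
elements of $\Gamma(R(y))$ are determined by their restrictions to
$R(y)$. So $\theta_1$ and $\theta_2$ agree on $F(y)$.

Finally, write $K=R(y)(t)$ as in Lemma~\ref{unram}. The minimal
polynomial $q$ of $t$ remains irreducible over $F(y)$, and $\theta_1(t)=
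\theta_2(t)=\zeta(t)$ is a simple root of $\zeta(q)$. Hence $\theta_1=
\theta_2$ by Lemma~\ref{root}.
\end{proof}

%
%
\section{Obstructions to embeddings of $M(K)$ in $M(KF)$}
\label{sectobs}
In this section we assume that a $\xi$-embedding $\iota$ exists, and we
fix an ordering of $F$ which induces $\xi$. We show that the points where
a rational function over $F$ is small can then be separated from those
where it is large by a set defined over $R$. This links part b) of
Theorem~\ref{main} with the theorem of Marker and Steinhorn \cite{ms},
in which the condition $\ovl F=R$ characterizes definability of types. We
will not need that theorem.

\begin{lemma}                                     \label{sep}
Take $1\leq m\leq n$, a cube $B=(-\rho,\rho)^m\subseteq R^m$ with
$0<\rho\in R$, and a non-zero $h\in F(X_1,\ldots,X_m)$. Then there are
disjoint semialgebraic sets $S,W\subseteq B$ with $\dim W<m$ such that
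for all $a\in B\setminus W$, $h(a)$ is defined and
\[
|h(a)|\leq 1/2\;\Longrightarrow\;a\in S\;\Longrightarrow\;|h(a)|<2\>.
\]
\end{lemma}
\begin{proof}
First, let $m=n$. Choose a regular system of parameters $x_1,\ldots,x_n
\in A$ at some point of $V$. By the semialgebraic Inverse Function
Theorem, $x=(x_1,\ldots,x_n)$ maps a semialgebraic neighborhood $U$ of
this point homeomorphically onto a cube around $0$. After multiplying $x$
by an element of $R$, we can assume that this cube is $B$. Set
$h^*:=1/(1+h(x)^2)\in H(KF)$. By Lemma~\ref{SW}, there is a non-zero
$b\in H(K)$ such that
\[
|\zeta(b)-\iota(\zeta)(h^*)|\><\>1/10\quad\mbox{for all }
\zeta\in M(K)\>.
\]
Take a non-zero $g\in A$ which is a multiple of a denominator of $b$ and
satisfies Lemma~\ref{eval} for $b$, for $h^*$ and for the denominator of
$h(x)$. If $g(p)\ne 0$ and $\zeta$ is centered at $p$, then that lemma
applies to $\iota(\zeta)$ and yields $|\xi(b(p))-\xi(h^*(p))|<1/10$.
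Now $|h(x(p))|\leq 1/2$ implies $h^*(p)\geq 4/5$, and $|h(x(p))|\geq 2$
implies $h^*(p)\leq 1/5$. So we can take
\[
W:=x(\{p\in U\mid g(p)=0\})\,,\quad
S:=x(\{p\in U\mid g(p)\ne 0\,,\;b(p)>1/2\})\>.
\]
If $m<n$, we view $h$ as a function of $n$ variables and then fix the
last $n-m$ coordinates such that the slice of $W$ has dimension less than
$m$.
\end{proof}

The following proposition completes the proof of Theorem~\ref{main}.

\begin{proposition}
The group $vR$ is convex in $v_\xi F$. If $n\geq 2$, then $\ovl F=R$.
\end{proposition}
\begin{proof}
Suppose that $vR$ is not convex. Then there are $f\in F$ and $r,\rho\in
R$ such that $0<r<f<\rho$ and $v_\xi f\notin vR$. For positive $a\in R$,
the quotient $a/f$ is infinitesimal or infinitely large. Hence by
Lemma~\ref{sep} for $h=X_1/f$, the set $D=\{a\in R\mid 0<a<f\}$ differs
from a semialgebraic set by finitely many points. So $D$ has a supremum
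in $R$. This is impossible because $2D=D$.

\smallskip
Now let $n\geq 2$ and suppose that some $f\in\cO$ has its residue in
$\ovl F\setminus R$. We can assume that $|f|<1$. For each $a\in R$, the
element $f-a$ is a unit of $\cO$, so its value lies between two elements
of $vR$. By what we have just shown,
\begin{equation}                                  \label{val}
v_\xi(f-a)\in vR\quad\mbox{for all }a\in R\>.
\end{equation}
Thus $f-a=ru$ with $r\in R$ and $\xi(u)\ne 0,\infty$. Setting $a'=a+rc$
for a rational number $c$ close to $\xi(u)$, we find:
\begin{equation}                                  \label{better}
\mbox{for every $a\in R$ there is $a'\in R$ with }
|f-a'|<|f-a|/100\>.
\end{equation}
We apply Lemma~\ref{sep} with $\rho=2$ and $h=(X_1-f)/X_2\,$, and
consider the semialgebraic set
\[
J\>:=\>\{t\in R\mid 0<t<1\mbox{ and }(a,t)\in S\mbox{ for some }a\}\>.
\]
For all but finitely many $t$, the slice $W_t=\{a\mid(a,t)\in W\}$ is
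finite. If $W_t$ is finite and $4|f-a|<t<1$ for some $a\in R$, then $t\in
J$, because $|h(a',t)|\leq 1/2$ for all $a'$ with $|a'-a|<t/4$. Hence
(\ref{better}) for $a=0$ shows that $J\ne\emptyset$. If $t\in J$, then
$|f-a|<2t$ for some $a\in R$, so $|f-a'|<t/50$ for some $a'\in R$.
Consequently, $J$ meets $(t/4,t/2)$. This proves that $\inf J=0$.

The closure of $\{(a,t)\in S\mid t>0\}$ is closed, bounded and
semialgebraic, so its projection to the second coordinate is closed.
Therefore, this closure contains a point $(a_0,0)$. For every positive
$\varepsilon\in R$ there is then $(a,t)\in S$ with $|a-a_0|<\varepsilon$
and $0<t<\varepsilon$, whence $|f-a_0|<3\varepsilon$. This contradicts
(\ref{val}).
\end{proof}

%
%
\section{The cohomology of $M(K)$ and embeddings of products}
\label{sectcoh}
Let us first explain why $M(K)$ cannot contain a closed disc. By
Lemma~\ref{SW}, its two coordinates could be approximated by some $a,b\in
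H(K)$. Then $\xi\mapsto\xi(a/b)$ would be a continuous mapping from the
disc to $\PP^1(\R)$ of degree $\pm 2$ on the boundary, which is
impossible. Quotients of coordinate functions are also behind the results
of \cite{bp} and \cite{b5}. For general cohomology classes, we have to
pass to finite extensions of $K$.

Recall that for a compact Hausdorff pair $(Y,Z)$, the group $\check
H^2(Y,Z)$ consists of the homotopy classes of mappings $(Y,Z)\rightarrow
(\PP^\infty(\C),*)$. So it classifies the pairs $(E,s)$, where $E$ is a
complex line bundle on $Y$ and $s$ is a section over $Z$ without zeros.
Addition corresponds to the tensor product, and the class of $(E,s)$ is
$0$ if and only if $s$ extends to a section over $Y$ without zeros.

\begin{lemma}                                     \label{twice}
The class of $(E,s)$ is annihilated by $2$ if and only if $E$ has a real
line subbundle which is spanned by $s$ over $Z$.
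\end{lemma}
\begin{proof}
If $s\otimes s$ extends to a section $w$ of $E\otimes_\C E$ without
zeros, then the two square roots of $w$ in each fiber span such a
subbundle. Conversely, choose a hermitian metric with $|s|=1$ on $Z$. If
$\pm z$ are the unit vectors in the subbundle, then $z\otimes z$ extends
$s\otimes s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}\,a)]
Take closed sets $Z\subseteq Y\subseteq M(K)$ and a class in $\check
H^2(Y,Z)$. Since $Y$ is compact, the class is given by a continuous
family $P(\xi)$, $\xi\in Y$, of orthogonal projections of rank $1$ in
some $\C^m$ such that for $\xi\in Z$, the image of $P(\xi)$ is spanned by
the first basis vector $e_1\,$. Here $E$ is the image of $P$, and
$s=e_1\,$.

By Lemma~\ref{SW}, there is a hermitian matrix $Q$ with entries in
$H(K)[i]$ such that $\|\xi(Q)-P(\xi)\|<1/2$ on $Y$, in the operator norm.
Then $\xi(Q)$ has exactly one eigenvalue $\mu(\xi)>1/2$; it is simple and
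depends continuously on $\xi$. If $z$ is an eigenvector for $\mu(\xi)$,
then $P(\xi)z\ne 0$, since otherwise $|\xi(Q)z|<|z|/2$.

The characteristic polynomial of $Q$ lies in $H(K)[T]$, and so does each
of its monic irreducible factors $q\in K[T]$. As $\mu(\xi)$ is simple,
$Y$ is the disjoint union of the finitely many closed sets
\[
Y_q\>:=\>\{\xi\in Y\mid\mu(\xi)\mbox{ is a root of }\xi(q)\}\>.
\]
So it suffices to find a subbundle as in Lemma~\ref{twice} over each
non-empty $Y_q\,$. Set $K'=K(t)$ with $q(t)=0$. Lemma~\ref{root} provides
a continuous mapping $Y_q\ni\xi\mapsto\xi'\in M(K')$ such that $\xi'$
extends $\xi$ and $\xi'(t)=\mu(\xi)$. In particular, $K'$ is formally
real. Choose a non-zero $u\in K'(i)^m$ with $Qu=tu$ and with first
coordinate $0$ or $1$. We view $u$ as a vector in $(K')^{2m}$. Then
$\xi'[u]$ is a real line in $\R^{2m}=\C^m$ which depends continuously on
$\xi$. Its non-zero elements are eigenvectors of $\xi(Q)$ for $\mu(\xi)$,
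and their first coordinate is real. Hence the lines $P(\xi)(\xi'[u])$
form a real line subbundle of $E$, and they are equal to $\R e_1$ for
$\xi\in Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{prod}]
If $X_j$ is not boolean, then it has a connected component $C_j$ with two
distinct points $a_j,b_j\,$. By the exact sequence of the pair, the
coboundary of the characteristic function of $a_j$ is a class in $\check
H^1(C_j,\{a_j,b_j\})$ which remains non-zero over $\Q$. By the K\"unneth
formula over $\Q$, the cross product of these two classes has infinite
order. So $X_1\times X_2$ violates (C). A continuous injection into
$M(K)$ would be a homeomorphism onto a closed subspace, in contradiction
to Theorem~\ref{real}\,a). The torus and the disc are such products. The
product of a realizable space and a boolean space is realizable by
\cite{eo}.
\end{proof}

%
%
\section{Line subbundles}                          \label{sectline}
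Throughout this section, $X$ is a compact Hausdorff space which satisfies
(C). By a {\bf bundle} we mean a real vector bundle of constant positive
rank on a closed subset $Y$ of $X$, equipped with a metric. We identify
line bundles with their duals and write their tensor products by
juxtaposition.

A section of a bundle $E$ will be called {\bf aligned} if its values lie
in a line subbundle. Equivalently, it has the form $\sigma e$, where
$\sigma$ is a section of a line bundle $N$ and $e$ is a section of
$N\otimes E$ without zeros. We call $E$ {\bf good} if each of its
sections is a uniform limit of aligned sections. This does not depend on
the metric. Since sections over closed subsets can be extended,
restrictions of good bundles are good. Our goal is to show that all
bundles are good.

We will repeatedly use the following observation. If a line subbundle
contains a section $s$ wherever $|s|\geq\varepsilon$, then the orthogonal
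projection of $s$ to it differs from $s$ by at most $\varepsilon$.

\begin{lemma}                                     \label{local}
Take a bundle $E$ on $Y$ and a section $s$ of $E$.
\sn
a) \ If $E$ is good and $s$ has no zeros on the closed set $Z$, then $E$
has a line subbundle which is spanned by $s$ over $Z$.
\sn
b) \ If $E$ is good over some closed neighborhood of the zero set of $s$,
then $s$ is a uniform limit of aligned sections.
\sn
c) \ If $E$ is orientable of rank $2$, then $E$ is good.
\end{lemma}
\begin{proof}
a): Take a section $s'$ of a line subbundle $\Lambda$ such that
$|s-s'|<|s|$ on an open set $U\supseteq Z$. Choose a continuous $\rho:Y
\rightarrow[0,1]$ with support in $U$ and equal to $1$ on $Z$. Then $\rho
s+(1-\rho)s'$ has no zeros on $U$. The line bundle it spans on $U$ can be
glued to $\Lambda$ outside of the support of $\rho$.

b): For small $\varepsilon>0$, $E$ is good over $\{|s|\leq\varepsilon\}$.
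We apply a) there with $Z=\{|s|=\varepsilon\}$, glue the resulting
subbundle to $\R s$ on $\{|s|\geq\varepsilon\}$, and project $s$ to it.

c): Here $E$ is a complex line bundle, and we apply (C) and
Lemma~\ref{twice} with $Z=\{|s|\geq\varepsilon\}$.
\end{proof}

The main step is to remove the orientability assumption.

\begin{lemma}                                     \label{two}
Every sum $L_1\oplus L_2$ of two line bundles is good.
\end{lemma}
\begin{proof}
There are a closed smooth manifold $B$, a continuous $\pi:Y\rightarrow B$
and line bundles $\cL_1,\cL_2$ on $B$ such that $L_j\cong\pi^*\cL_j\,$;
we can take a product of two real projective spaces. Set $\cL=\cL_1\cL_2$
and $L=L_1L_2\,$. We say that $(L_1,L_2)$ has {\bf type} $(d,k)$ if these
data can be chosen such that $\dim B=d$ and $\cL$ has sections
$\ell_1,\ldots,\ell_k$ without common zeros. We proceed by lexicographic
induction on $(d,k)$, for all closed $Y\subseteq X$ simultaneously. If
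$\cL$ is trivial, in particular if $d=0$ or $k=1$, then
Lemma~\ref{local}\,c) applies.

Otherwise, we can assume that $\ell_1$ is smooth and transversal to the
zero section. Its zero set $B_1$ is a closed manifold of dimension $d-1$,
on which $\ell_2,\ldots,\ell_k$ have no common zeros. Let $Y_1$ be the
preimage under $\pi$ of a closed tubular neighborhood of $B_1\,$. Over
$Y_1\,$, the bundles $L_1$, $L_2$ and $L$ are pulled back from $B_1$ via
the tubular retraction. The zeros of $\ell:=\pi^*\ell_1$ lie in the
interior of $Y_1\,$.

Take a section $(f,t)$ of $L_1\oplus L_2\,$. We will apply
Lemma~\ref{local}\,b) three times. Each approximation can be made as
close as we wish after the previous ones have been fixed.

\smallskip
First, consider the section $(t,\ell)$ of $L_2\oplus L$. Over $Y_1\,$,
this bundle is good by the induction hypothesis, as $\dim B_1=d-1$. So we
can approximate
\[
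(t,\ell)\>\approx\>\tau\cdot(p,q)\>,
\]
where $\tau$ is a section of a line subbundle $N\subseteq L_2\oplus L$,
and $p,q$ are sections of $NL_2$ and $NL$ without common zeros. We can
assume that the zeros of $\tau q$, and hence those of $\tau$, lie in the
interior of $Y_1\,$.

\smallskip
Second, consider the section $(f,p)$ of $L_1\oplus NL_2\,$. Near its zero
set, $q$ trivializes the determinant $NL$ of this bundle. By
Lemma~\ref{local}\,c), we can approximate
\[
(f,p)\>\approx\>\sigma\cdot(f_1,p_1)\>,
\]
where $\sigma$ is a section of a line bundle $N'$, and $f_1,p_1$ are
sections of $N'L_1$ and $N'NL_2$ without common zeros.

\smallskip
Third, consider the section $(f_1,\tau)$ of $N'L_1\oplus N$. Its zero set
has a closed neighborhood $Y_2\subseteq Y_1$ on which $p_1$ has no zeros.
Over $Y_2$ we thus have $N'\cong NL_2\,$, and our bundle is isomorphic to
$NL\oplus N$. Let $B'$ be the projective bundle of $\cL_2\oplus\cL$ over
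$B_1\,$; it is a closed manifold of dimension $d$. The subbundle $N$
lifts the mapping $Y_2\rightarrow B_1$ to $B'$, and $N$ is the pullback
of the tautological bundle $\mathcal N$. The product of the line bundles
$\mathcal N\cL$ and $\mathcal N$ on $B'$ is the pullback of
$\cL|_{B_1}\,$, which has $k-1$ sections without common zeros. So
$(NL,N)$ has type $(d,k-1)$ over $Y_2\,$. By the induction hypothesis, we
can approximate
\[
(f_1,\tau)\>\approx\>\sigma'\cdot(f_2,\tau_2)\>,
\]
where $\sigma'$ is a section of a line bundle $N''$, and $f_2,\tau_2$
have no common zeros. We can assume that $\sigma'f_2$ and $p_1$ still
have no common zeros.

\smallskip
Altogether,
\[
(f,t)\>\approx\>(f,\tau p)\>\approx\>\sigma\cdot(f_1,\tau p_1)
\>\approx\>\sigma\sigma'\cdot(f_2,\tau_2p_1)\>.
\]
Where $f_2$ vanishes, neither $\tau_2$ nor $p_1$ does. So
$(f_2,\tau_2p_1)$ is a section of $N'N''\otimes(L_1\oplus L_2)$ without
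zeros, and the right hand side is aligned.
\end{proof}

\begin{proposition}                               \label{good}
Every bundle is good.
\end{proposition}
\begin{proof}
We use induction on the rank $r$, the case of $r=1$ being trivial. Let
$E$ have rank $r\geq 2$. Assume first that $E$ has a line subbundle
$\Lambda$, and write $E=\Lambda\oplus E'$. As $E'$ is good, every section
of $E$ is close to a section of $\Lambda\oplus\Lambda'$ for some line
subbundle $\Lambda'$ of $E'$. So $E$ is good by Lemma~\ref{two}.

It remains to show that every bundle $E$ of rank $r$ has a line
subbundle. Take sections $s_1,\ldots,s_k$ without common zeros; we use
induction on $k$. The case of $k=1$ is clear. If $k>1$, then
$s_2,\ldots,s_k$ have no common zeros on some closed neighborhood of the
zero set of $s_1\,$. There $E$ has a line subbundle and hence is good. By
Lemma~\ref{local}\,b), $E$ has an aligned section over all of $Y$, and
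thus a line subbundle.
\end{proof}

%
%
\section{Embeddings of compact metrizable spaces in
$M(\Q(x_1,x_2,\ldots))$}                           \label{sectreal}
Take a non-empty compact metrizable space $X$ which satisfies (C). For a
smooth projective variety $V$ over $\Q$, the set $V(\R)$ is a compact
manifold, and we consider mappings $X\rightarrow V(\R)$ with the topology
of uniform convergence. We will use Hironaka's elimination of
indeterminacies (\cite{hi}; see also \cite[Chapter~3]{ko}): {\it for
every $g\in\Q(V)$ there is a composition $V'\rightarrow V$ of finitely
many blow-ups with smooth irreducible centers such that $g$ defines a
morphism $V'\rightarrow\PP^1$.}

\begin{lemma}                                     \label{lift}
Let $\pi:V'\rightarrow V$ be such a composition of blow-ups. Then every
continuous $\varphi:X\rightarrow V(\R)$ is a uniform limit of mappings
$\pi\circ\varphi'$ with $\varphi':X\rightarrow V'(\R)$ continuous.
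\end{lemma}
\begin{proof}
It suffices to treat one blow-up, with center $C$. Outside of $C(\R)$,
$\pi$ is a homeomorphism on real points. Identify a smooth tubular
neighborhood of $C(\R)$ with the normal bundle $\nu$. Its preimage in
$V'(\R)$ is then the space of pairs $(\lambda,u)$, where $\lambda$ is a
line in a fiber of $\nu$ and $u\in\lambda$, and $\pi(\lambda,u)=u$ (see
\cite[Chapter~II]{ak}).

Take $\varepsilon>0$. Let $Y$ and $Z$ be the preimages under $\varphi$ of
the closed disc bundle and the sphere bundle of radius $\varepsilon$ in
$\nu$. Let $E$ be the pullback of $\nu$ under the mapping $Y\rightarrow
C(\R)$ induced by $\varphi$. Then $\varphi|_Y$ is a section $s$ of $E$
without zeros on $Z$. By Proposition~\ref{good} and
Lemma~\ref{local}\,a), $E$ has a line subbundle $\Lambda$ which is
spanned by $s$ over $Z$. Let $s'$ be the orthogonal projection of $s$ to
$\Lambda$. We set $\varphi'=(\Lambda,s')$ on $Y$, and $\varphi'=\pi^{-1}
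\circ\varphi$ on the closed set $(X\setminus Y)\cup Z$. These definitions
agree on $Z$, so $\varphi'$ is continuous. At each point, $\pi\circ
\varphi'$ and $\varphi$ are equal or lie in the same normal disc of
radius $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}\,b)]
List the elements of $K:=\Q(x_1,x_2,\ldots)$ as $g_1,g_2,\ldots$, with
repetitions allowed, such that $g_j\in\Q(x_1,\ldots,x_j)$. Let $V_0$ be a
point. We obtain $V_j$ from $V_{j-1}\times\PP^1$, where $x_j$ is the
coordinate on $\PP^1$, by blow-ups as above which turn $g_j$ into a
morphism. Then $V_j$ has function field $\Q(x_1,\ldots,x_j)$. We denote
the projections by $\pi_{ji}:V_j\rightarrow V_i$ and fix a metric $d_i$
on $V_i(\R)$.

As $X$ is metrizable, there is a sequence $u_1,u_2,\ldots$ which is dense
among the continuous functions $X\rightarrow[0,1]$. We inductively choose
continuous mappings $\varphi_j:X\rightarrow V_j(\R)$ such that on all of
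$X$,
\begin{align*}
d_i(\pi_{ji}\circ\varphi_j\,,\,\pi_{j-1,i}\circ\varphi_{j-1})
&\><\>2^{-j} &&\mbox{for } i<j\>,\\
|x_i\circ\varphi_j-u_i| &\><\>1/4 &&\mbox{for } 1\leq i\leq j\>.
\end{align*}
This is possible by Lemma~\ref{lift}, because these are open conditions
on the induced mapping to $V_{j-1}(\R)\times\PP^1(\R)$, and
$(\varphi_{j-1},u_j)$ satisfies them. The uniform limits $\psi_i:=\lim_j
\pi_{ji}\circ\varphi_j$ are continuous, $\pi_{ji}\circ\psi_j=\psi_i\,$,
and $|x_i\circ\psi_i-u_i|\leq 1/4$.

For $a\in X$ and $g\in K$, we set
\[
\iota(a)(g)\>:=\>g(\psi_j(a))\>\in\>\PP^1(\R)\>,
\]
where $j$ is so large that $g$ is a morphism on $V_j\,$. The elements on
which $\iota(a)$ is finite form the union of the local rings of the $V_j$
at the points $\psi_j(a)$, and $\iota(a)$ is a homomorphism on this ring.
Every other element has an inverse which is sent to $0$. So $\iota(a)\in
M(K)$. The mapping $\iota$ is continuous since all $a\mapsto\iota(a)(g)$
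are. If $a\ne b$, then $|u_i(a)-u_i(b)|>1/2$ for some $i$, whence
$\iota(a)(x_i)\ne\iota(b)(x_i)$. Thus $\iota$ embeds $X$ as a closed
subspace of $M(K)$.

\smallskip
By \cite{eo}, it follows that $X$ is realizable. We include an argument
which shows that the field can be taken countable. By Zorn's Lemma, there
is a maximal pair $(K',\iota')$, where $K'\supseteq K$ is a subfield of a
fixed algebraic closure of $K$ and $\iota':X\rightarrow M(K')$ is
continuous with $\res\circ\iota'=\iota$. Suppose that some $\xi\in M(K')$
is not in $\iota'(X)$. By Lemma~\ref{SW}, some $b\in H(K')$ is positive
on $\iota'(X)$ and negative at $\xi$. Then $b$ is not a square. We apply
Lemma~\ref{root} to $T^2-b$ and the positive roots of its reductions, and
find that $\iota'$ lifts to $M(K'(\sqrt b))$. This contradicts
maximality. Hence $\iota'$ is a homeomorphism onto $M(K')$.
\end{proof}

%
%
\section{A non-metrizable example}                 \label{sectex}
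We will use a theorem of Wilson \cite{wi}: {\it the Menger curve admits a
continuous open mapping with totally disconnected fibers onto every
non-degenerate locally connected metrizable continuum.} For the dimension
theory in the following proof, see \cite{en}. The choice of $\alpha$ and
$\beta$ in it is the classical free set argument of Kuratowski and
Sierpi\'nski.

\begin{theorem}
There is a compact Hausdorff space of covering dimension at most $1$,
hence satisfying {\rm (C)}, which does not embed in any space of
$\R$-places.
\end{theorem}
\begin{proof}
Set $I=[-1,1]$. For each non-empty finite $S\subseteq\omega_2\,$, choose a
mapping $\pi_S$ as in Wilson's theorem from a copy $Z_S$ of the Menger
curve onto $I^S$. We define
\[
X\>:=\>\Big\{(x,(z_S)_S)\in I^{\omega_2}\times\prod_S Z_S\;\Big|\;
\pi_S(z_S)=x|_S\mbox{ for all }S\Big\}\>.
\]
This is the inverse limit of the compact metrizable spaces $X_T$ which
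are defined in the same way with a non-empty finite $T\subseteq\omega_2$
in place of $\omega_2\,$. The projection $X_T\rightarrow Z_T$ has totally
disconnected fibers, so $\dim X_T\leq 1$ by the Hurewicz theorem on
dimension-lowering mappings. Therefore, $\dim X\leq 1$.

Suppose that $X\subseteq M(K)$. For each $\alpha<\omega_2\,$, choose
$b_\alpha\in H(K)$ such that $|b_\alpha-x_\alpha|<1$ as functions on $X$.
We say that the coordinates $x_\gamma$ and $z_S$ with $\gamma\in S$ {\bf
involve} $\gamma$. A continuous function on $X$ depends on only countably
many coordinates. So there is a countable set $T_\alpha\ni\alpha$ such
that $b_\alpha$ is a function of coordinates which involve only elements
of $T_\alpha\,$. Choose $\beta\notin\bigcup_{\alpha<\omega_1}T_\alpha$
and then $\alpha\in\omega_1\setminus T_\beta\,$.

Let $X'$ consist of the points which agree with a fixed point of $X$ in
all coordinates involving neither $\alpha$ nor $\beta$. Let $Y_\alpha$ be
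the projection of $X'$ to the coordinates which involve $\alpha$ but not
$\beta$, and define $Y_\beta$ symmetrically. On $X'$, the function
$b_\alpha$ factors through $Y_\alpha\,$, and $b_\beta$ factors through
$Y_\beta\,$. The mappings
\[
x_\alpha:Y_\alpha\rightarrow I\,,\qquad x_\beta:Y_\beta\rightarrow I\,,
\qquad X'\rightarrow Y_\alpha\times Y_\beta
\]
are fiber products of pullbacks of the $\pi_S\,$, so they are open and
surjective.

The zero set of $b_\alpha$ in $Y_\alpha$ is not open. Otherwise,
$\{b_\alpha>0\}$ would be open and closed, and so would be its image in
$I$, which contains $1$ but not $-1$. Hence $b_\alpha$ has a zero
$p_\alpha\in Y_\alpha$ in the closure of $\{b_\alpha\ne 0\}$. Choose
$p_\beta\in Y_\beta$ in the same way, and take $\xi\in X'$ above
$(p_\alpha,p_\beta)$. By openness, every neighborhood of $\xi$ contains
places where $b_\alpha=0\ne b_\beta\,$, and places where $b_\beta=0\ne
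b_\alpha\,$. The former send $b_\alpha/b_\beta$ to $0$, and the latter
send it to $\infty$. This contradicts the continuity of the evaluation at
$b_\alpha/b_\beta\,$.
\end{proof}

\sn
{\bf Open Problem:} The space in this proof has weight $\aleph_2\,$. Is
every compact Hausdorff space of weight $\aleph_1$ which satisfies (C)
realizable?

\end{document}
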